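\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\step}[1]{\medskip{\sl #1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Mean field limit on polynomial time scales]{Mean field limit on polynomial time scales for the three dimensional Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles in dimension three, whose gravitational or Coulomb interaction is softened at a length which may be as small as $N^{-1/2+\eta}$. We prove that they follow the characteristics of the Vlasov-Poisson equation for as long as the linearized dynamics amplifies perturbations by less than a small power of $N$. We then show that this amplification is polynomial in time around every isotropic galaxy with a decreasing Lipschitz profile, for instance a King model. Such a galaxy is therefore collisionless during $N^c$ crossing times: every star stays close to its mean-field orbit, and the root mean square error is at most $N^{-1/2+\eta}$. The proof uses Antonov's inequality and no Landau damping. Without softening, the problem remains open.
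\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $N$ particle system}

Let $K(x)=\pm x/(4\pi|x|^3)$ on $\R^3$, with the sign $+$ for a plasma and $-$ for gravity. We fix a smooth radial probability density $\chi$ supported in the unit ball, and set $\chi_b=b^{-3}\chi(\cdot/b)$ and $K_b=K*\chi_b$. Then $K_b(0)=0$, Newton's theorem gives $K_b(x)=K(x)$ for $|x|\ge b$, and
\begin{equation}\label{eq:K}
|\nabla^nK_b(x)|\le C(|x|+b)^{-2-n},\qquad n=0,1,2.
\end{equation}
Given a softening length $\ep$, the particles $Z_i=(X_i,V_i)$ obey
\begin{equation}\label{eq:Npart}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K_\ep(X_i-X_j),\qquad i\le N .
\end{equation}
The initial phases $z_i=Z_i(0)$ are independent with law $f_0$, and $\mu_N(t)=\frac1N\sum_i\delta_{Z_i(t)}$ is the empirical measure. The expected limit is the Vlasov-Poisson equation, with the unsoftened force:
\begin{equation}\label{eq:VP}
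\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho_f,\qquad \rho_f=\int f\,dv .
\end{equation}
We denote by $\Phi_{t,s}$ its characteristic flow from time $s$ to time $t$. The orbits $\bar Z_i(t)=(\bar X_i,\bar V_i)(t)=\Phi_{t,0}(z_i)$ are independent, with law $f_t$.

\subsection{About the time of validity of the limit}

The limit is classical for smooth forces \cite{BH,Dob}. In dimension one, Hauray \cite{Hau} obtained it for the exact force from a weak-strong stability estimate. The constants in these estimates grow exponentially in time, so they say nothing beyond times of order $\log N$.

For singular forces in higher dimension, the known results concern bounded time intervals. Mild singularities are treated in \cite{HJ,BDJ}, and the planar Coulomb force in \cite{DJ}. In dimension three, the admissible softening was $N^{-1/3+\eta}$ in \cite{LP}, then $N^{-7/18+\eta}$ in \cite{Grass} and $N^{-5/12+\eta}$ in \cite{FHP}. Recently He and Lin \cite{HL1,HL2} removed the softening, on a short time interval depending on $f_0$.

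In stellar dynamics, however, equation \eqref{eq:VP} is used to describe equilibria over many crossing times. This requires some stability: near unstable equilibria the approximation can fail at times of order $\log N$ \cite{HKN}. Polynomial times have been reached for smooth forces near spatially homogeneous equilibria \cite{CR,Due}. We know of no published result of this kind for a galaxy, that is, for an inhomogeneous equilibrium and a force converging to Newton's. Our aim is to prove one.

\subsection{A stability estimate governed by the linearized equation}

Let $\mathcal H\subset L^2(\R^3;\R^3)$ be the closed subspace of gradients. For $e\in C([0,T];\mathcal H)$, the linear response to the force $e$ is $\mathcal Re=K*\rho_g$, where
\begin{equation}\label{eq:lin}
\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=-e\cdot\nabla_vf,\qquad g(0)=0 .
\end{equation}
The Vlasov-Poisson equation linearized at $f$, with an external force $e_0$, then reads $e-\mathcal Re=e_0$.

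\begin{defi}\label{def:temp}
A solution $f$ of \eqref{eq:VP} on $[0,T]$, with $f_0$ a probability density and $1\le T\le\Theta$, is \emph{$\Theta$-tempered} if for all $s,t\in[0,T]$:
\begin{itemize}
\item[i)] $\supp f_t\subset\{|z|\le\Theta\}$, $\|f_0\|_{W^{1,\infty}}\le\Theta$ and $\|E_t\|_{W^{2,\infty}}\le\Theta$;
\item[ii)] $|D\Phi_{t,s}|\le\Theta$ on $\supp f_s$;
\item[iii)] $\|e(t)\|_{L^2}\le\Theta\sup_{t'\le t}\|(e-\mathcal Re)(t')\|_{L^2}$ for all $e\in C([0,t];\mathcal H)$.
\end{itemize}
\end{defi}

Our main result holds for both signs of the force. Below, $W_1$ is the Wasserstein distance of order one.

\begin{thm}\label{thm:main}
Let $0<\eta\le\frac16$. There exist $c>0$ and $N_0$, depending only on $\eta$ and $\chi$, with the following property. Assume that $N\ge N_0$, that
$$
N^{-1/2+\eta}\le\ep\le N^{-1/4},
$$
and that $f$ is $N^c$-tempered on $[0,T]$. Then, with probability at least $1-N^{-c}$,
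\begin{equation}\label{eq:main}
\begin{gathered}
\max_{i}\,\sup_{t\le T}|Z_i-\bar Z_i|\le N^{-1/4},\qquad
\Bigl(\frac1N\sum_i\sup_{t\le T}|Z_i-\bar Z_i|^2\Bigr)^{1/2}\le N^{-1/2+\eta},\\
\sup_{t\le T}W_1(\mu_N(t),f_t)\le N^{-1/6+\eta}.
\end{gathered}
\end{equation}
\end{thm}

\subsection{Existence of tempered solutions}

Without any stability assumption, we have the following bounds.

\begin{prop}\label{prop:rough}
For a probability density $f_0\in C_c^\infty(\R^6)$ and $T\ge1$, the solution of \eqref{eq:VP} is $\Theta$-tempered on $[0,T]$ for some finite $\Theta$. A compactly supported Lipschitz steady state of mass one with $E\in W^{2,\infty}$ is $Ce^{CT}$-tempered on $[0,T]$.
\end{prop}

We call \emph{isotropic galaxy} a steady state of mass one of the gravitational equation, of the form
$$
Q=F(H),\qquad H=\tfrac12|v|^2+\phi(|x|),\qquad \Delta\phi=\rho_Q,\qquad\phi(\infty)=0 .
$$
Here $\phi$ is continuous, and $F$ is locally Lipschitz, vanishes on $[H_0,\infty)$ for some $H_0<0$, and is $C^1$ with $F'<0$ on $(-\infty,H_0)$. The King models $F\propto(e^{H_0-H}-1)_+$ and the polytropes $F\propto(H_0-H)_+^n$, $1\le n<\frac72$, are the usual examples.

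\begin{prop}\label{prop:gal}
An isotropic galaxy $Q$ is $C_QT^5$-tempered on $[0,T]$ for all $T\ge1$.
\end{prop}

\subsection{Mean-field limit for galaxies}

Theorem~\ref{thm:main} and Proposition~\ref{prop:gal} give at once the result we were aiming at.

\begin{cor}\label{cor:gal}
Let $\eta$, $c$ and $\ep$ be as in Theorem~\ref{thm:main}, and let $f_0=Q$ be an isotropic galaxy. For $N$ large enough, the estimates \eqref{eq:main} hold with $f_t=Q$ and
$$
T=N^{c/6},
$$
with probability at least $1-N^{-c}$. On that event, the energy $H(Z_i)$ of every star changes by at most $CN^{-1/4}$, and no star escapes.
\end{cor}

In the same way, Proposition~\ref{prop:rough} gives \eqref{eq:main} up to a time $c'\log N$ around possibly unstable steady states. It also gives \eqref{eq:main} on any bounded interval for arbitrary data in $C_c^\infty$, which for such data improves the exponent $5/12$ of \cite{FHP}.

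\subsection{Propagation of molecular chaos}

The first bound in \eqref{eq:main} couples all the $N$ trajectories with independent ones. In particular, for every $k\le N$, the law of the first $k$ paths is within $N^{-c}+N^{-1/4}$ of the product law, in the Prokhorov distance built on the uniform norm in time and labels. Some comments are in order.

\begin{itemize}
\item The exponent $1/2$ in the mean square error is optimal. Indeed the center of mass of the $N$ stars drifts with a velocity of order $N^{-1/2}$.

\item We do not remove the softening, and the limit for the exact force remains open beyond the time of \cite{HL1,HL2}. Our method stops at $\ep\approx N^{-1/2}$, where a typical closest encounter changes the linearized $N$-body flow by a quantity of order one. This is the mechanism behind the exponential instability discussed in \cite{GHH}. Our exponent $c$ is also small, so we stay far below the expected relaxation time $N/\log N$.

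\item The absolute value of the force gradient has mean of order $\log N$, so Gr\"onwall's lemma cannot reach polynomial times. We invert instead the linearized particle system. Its low frequencies are close to the linearized Vlasov-Poisson equation. Its high frequencies form a random matrix, which is small by velocity averaging \cite{GLPS} and Rudelson's inequality \cite{Rud}.

\item When $\ep<N^{-1/3}$, some slow encounters deflect particles by much more than $\ep$, and these particles can deflect others. Sorting particles according to their encounters is an idea of \cite{Grass,FHP}, and estimates uniform over a net of test paths are used in \cite{HL1}. Here we use a hierarchy of levels which is closed under such secondary deflections. The time of passage arguments are in the spirit of \cite{Pfa}, and the moment bound used for counting is of the type of \cite{KV}.
\end{itemize}

\section{Proofs of the main results}

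\subsection{Notation and geometry of encounters}

We set
$$
\la=N^{-1/2+\eta},\qquad u=\frac1{N\la^2}=N^{-2\eta},\qquad \La=u^{-1/200},\qquad\Theta=N^c .
$$
We write $A\lesssim B$ when $A\le\Theta^CB$ for $N$ large, with $C$ depending only on $\eta$ and $\chi$. Finitely many such estimates are used, and $c$ is chosen so small that all the factors $\Theta^C$ are below $\La^{1/100}$. Note that $\log N$, $T$, $\|\rho_{f_t}\|_\infty$ and $\|\nabla f_t\|_\infty$ are all $\lesssim1$. ``With high probability'' means with probability at least $1-C\Theta^{-2}$.

For $k\ge0$ we define a deviation, an impulse, a speed and a fraction of particles:
$$
\delta_k=\La^{4k-1}\la,\qquad\kappa_k=\La^{-11}\delta_k,\qquad w_k=\frac1{N\la\kappa_k},\qquad p_k=u^{5/2}\frac{\la^2}{\delta_k^2}.
$$
Let $m$ be the largest integer with $w_m\ge\La\delta_m$. It depends only on $\eta$, and $m\ge1$ because $N\la^3\le1$. Direct computations give $w_0\le1$ and
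\begin{gather}
\La\delta_m\le w_m\le\La^9\delta_m,\qquad \frac{\La^2}{N\la}\le\delta_m^2,\qquad w_m^2\le\frac{\La^{20}}{N\la}\le N^{-1/2},\label{eq:top}\\
N\delta_k^2w_{k-1}^4\le p_k\le1,\qquad w_{k-1}^3\le p_k,\qquad N\delta_k^2p_k\le1\qquad(1\le k\le m).\label{eq:pk}
\end{gather}

The flow is bi-Lipschitz on the support:
\begin{equation}\label{eq:bilip}
|\Phi_{t,s}z-\Phi_{t,s}z'|\lesssim|z-z'|,\qquad z,z'\in\supp f_s,\quad s,t\in[0,T].
\end{equation}
For $|z-z'|\le\Theta^{-5}$ this follows by linearizing along the orbit of $z$, using i), ii) and a continuity argument. Otherwise it follows from the bound on the supports.

We write $X_t(z)$ for the position of $\Phi_{t,0}z$, and for $i\ne j$
$$
\bar X_{ij}=\bar X_i-\bar X_j,\qquad d_{ij}=\min_{t\le T}|\bar X_{ij}|,\qquad D_{ij}=|z_i-z_j|,\qquad\kappa_{ij}=\frac1{N(d_{ij}+\la)D_{ij}} .
$$
Thus $d_{ij}\le D_{ij}\le2\Theta$. By \eqref{eq:bilip}, $D_{ij}$ measures the relative speed during a close encounter, so $\kappa_{ij}$ is the size of the impulse exchanged. If $\kappa_{ij}\ge\kappa_k$ then $D_{ij}\le w_k$. If $\kappa_{ij}<\kappa_k$ with $k\le m$, then $D_{ij}\ge\la$. For this reason the dyadic sums below involve $\lesssim1$ classes.

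\begin{lem}\label{lem:pass}
On a subinterval of $[0,T]$, assume that $|y_0|+|\dot y_0|\gtrsim\omega$ and $|\ddot y_0|\lesssim\omega$. Let $y=y_0+\gamma$ with $|\gamma|+|\dot\gamma|\le\La^{-1/10}\omega$. Then for $b>0$ and $n=2,3$,
$$
\int\frac{dt}{(|y|+b)^n}\lesssim\frac1{(\min|y|+b)^{n-1}\,\omega}.
$$
This applies in particular to $y_0=\bar X_{ij}$ and $\omega=D_{ij}$.
\end{lem}

\begin{proof}
It is enough to show that $|y|\le r$ during a time $\lesssim r/\omega$, and to sum over dyadic $r$. Let $\omega'=\Theta^{-C}\omega$ be a lower bound for $|y_0|+|\dot y_0|$. The claim is trivial if $r\ge\omega'/4$. Otherwise, cut the interval into $\lesssim1$ pieces on which $\dot y_0$ varies by at most $\omega'/8$. If $|y(t)|\le r$, then $|\dot y_0(t)|\ge\omega'/2$. The component of $\dot y$ along $\dot y_0(t)$ then exceeds $\omega'/4$ on the whole piece containing $t$. So this piece contributes at most $8r/\omega'$.
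\end{proof}

\begin{lem}\label{lem:vol}
Let $z,z''\in\supp f_0$, let $r,w,w'>0$, and let $\gamma$ be a curve with $|\dot\gamma|\le w$. If $z'$ has law $f_0$, then
$$
\PP\Bigl(|z'-z|\le w,\ |z'-z''|\le w',\ \min_t|X_t(z)+\gamma(t)-X_t(z')|\le r\Bigr)\lesssim r^2w\,w'^3 .
$$
\end{lem}

\begin{proof}
If $r>w$, the first two conditions already have probability $\lesssim w^3w'^3$. If $r\le w$, take a time grid of step $r/w$, which has $\lesssim w/r$ points. By \eqref{eq:bilip}, at one of these times $\Phi_{t,0}z'$ has its position in a given ball of radius $\lesssim r$ and its velocity in a given ball of radius $\lesssim w'$. We conclude with $f_t\le\Theta$.
\end{proof}

We mostly use this lemma with $z''=z$ and $w'=w$, where the bound is $r^2w^4$.

\subsection{Levels, and estimates on the independent orbits}

We give each particle a level, by downward induction on $k=m,\dots,1$. The particle $i$ has level $k$ if it has no higher level and there is $j\ne i$ satisfying one of the following rules:
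\begin{itemize}
\item[(L1)] $\kappa_{ij}\ge\kappa_{k-1}$, or else $d_{ij}\le3\delta_k$ and $D_{ij}\le w_{k-1}$;
\item[(L2)] $j$ has a level $l>k$, $d_{ij}\le3\delta_l$ and $D_{ij}\le w_{k-1}$.
\end{itemize}
The remaining particles have level $0$ and form the set $\mathcal I_0$. Levels depend only on the initial data. We shall prove that a particle of level $k$ deviates by less than $\delta_k$.

A pair is a \emph{binary} if $\kappa_{ij}\ge\kappa_m$, or if $d_{ij}\le3\delta_m$ and $D_{ij}\le w_m$. Both members of a binary have level $m$, and $D_{ij}\le w_m$. By construction, if $i$ has level $k$, $j\neq i$ has level $l$, and $\{i,j\}$ is not a binary, then
\begin{equation}\label{eq:NR}
\kappa_{ij}<\kappa_k,\qquad\text{and}\qquad d_{ij}\le3\delta_{\max(k,l)}\ \Longrightarrow\ D_{ij}>w_k\ge\La\delta_m .
\end{equation}

Let $\Gamma_k$ be the set of Lipschitz curves on $[0,T]$ with $|\gamma|,|\dot\gamma|\le\delta_k$. For the uniform norm, it contains an $r$-net whose cardinality has logarithm $\lesssim1+\delta_k/r$. We also set
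$$
b_k=\max(\la,\delta_k/\La),\qquad K^{(k)}=K_{\max(\ep,b_k)} .
$$
The kernel $K^{(k)}$ satisfies \eqref{eq:K} with $b=b_k$, it equals $K_\ep$ outside the ball of radius $b_k$, and $K^{(0)}=K_\ep$. We note that
\begin{equation}\label{eq:comp}
|x|+b_k\le4\La\,(|x+y|+b_k)\qquad\text{when }|y|\le3\delta_k .
\end{equation}

\begin{lem}\label{lem:sample}
With high probability, the following holds for all $i$, all $r,w\ge\la$, $0\le k\le m$, $1\le l\le m$, $\gamma\in\Gamma_k$ and $t\le T$.
\begin{itemize}
\item[(a)] No particle is in two binaries, and there are $\lesssim Np_l$ particles of level $l$.
\item[(b)] $\#\{j\ne i:\ d_{ij}\le r,\ D_{ij}\le w\}\lesssim1+Nr^2w^4$.
\item[(c)] $\#\{j\ne i\text{ of level }l:\ d_{ij}\le r,\ D_{ij}\le w\}\lesssim1+Nr^2w\,p_l$.
\item[(d)] If $w\ge\delta_k$, then
$$\#\{j\ne i:\ \min|\bar X_{ij}+\gamma|\le r,\ D_{ij}\le w\}\lesssim1+Nr^2w^4+\delta_k/r .$$
\item[(e)] $\displaystyle\Bigl|\int_0^t\Bigl[\frac1N\sum_{j:\,\kappa_{ij}<\kappa_k}K^{(k)}(\bar X_{ij}+\gamma)-E_s(\bar X_i+\gamma)\Bigr]ds\Bigr|\lesssim\frac{\delta_k}\La$.
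\end{itemize}
\end{lem}

\begin{proof}
We may restrict $r$ and $w$ to dyadic values below $8\Theta$.

\step{Step 1. Binomial counts.}
Given $z_i$, the counts in (b), and in (d) for a fixed $\gamma$, are binomial. Their mean is $\lesssim Nr^2w^4$ by Lemma~\ref{lem:vol}. Chernoff's inequality gives (b). It also gives (d), after a union bound over an $r$-net of $\Gamma_k$, used with the radius $2r$. The probability that some $z_i$ has two neighbours within distance $w_m$ is $\lesssim N^3w_m^{12}\le\La^{120}u^3$. This proves the first half of (a).

We record a consequence of (b). For $b\ge\la$,
\begin{equation}\label{eq:S}
\frac1N\sum_{j:\,\kappa_{ij}<\kappa_k,\ D_{ij}\le w}\ \int_0^T\frac{dt}{(|\bar X_{ij}|+b)^3}\lesssim w^3+\frac{\kappa_k}b .
\end{equation}
Indeed, by Lemma~\ref{lem:pass}, each term of the dyadic class $d_{ij}+b\approx r$, $D_{ij}\approx w'$ is $\lesssim\min\bigl((Nr^2w')^{-1},\kappa_k/b\bigr)$. For $b=b_k$ and $w=2\Theta$, the right hand side of \eqref{eq:S} is $\lesssim1$.

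\step{Step 2. Chains.}
Let $j_0$ have level $k_0\ge1$, and follow the rule (L2) until (L1) applies. We obtain levels $k_0<\dots<k_\nu$ and indices $j_0,\dots,j_{\nu+1}$ such that
$$
d_{j_aj_{a+1}}\le3\delta_{k_{a+1}},\qquad D_{j_aj_{a+1}}\le w_{k_a-1}\qquad(a<\nu),
$$
and such that $(j_\nu,j_{\nu+1})$ satisfies (L1) with $k=k_\nu$. The indices are distinct, since $j_a$ has level $k_a$ for $a\le\nu$ and, (L1) being symmetric, $j_{\nu+1}$ has level at least $k_\nu$. There are at most $2^m$ sequences $(k_a)$, and we fix one. We call \emph{chain} any tuple of distinct indices satisfying these conditions on $d$, $D$ and $\kappa$.

By Lemma~\ref{lem:vol}, summed over the dyadic values of $d_{ij}+\la$, the rule (L1) has probability $\lesssim(\la^2+\delta_k^2)w_{k-1}^4\lesssim p_k/N$ given $z_i$. So, given $z_{j_0}$, the expected number of chains starting at $j_0$ is
\begin{equation}\label{eq:chain}
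\lesssim p_{k_\nu}\prod_{a<\nu}N\delta_{k_{a+1}}^2w_{k_a-1}^4
\le p_{k_0}\prod_{a<\nu}\frac{p_{k_{a+1}}\delta_{k_{a+1}}^2}{\delta_{k_a}^2}
=p_{k_0}\prod_{a<\nu}p_{k_a}\le p_{k_0}.
\end{equation}
Markov's inequality completes the proof of (a).

\step{Step 3. Proof of (c).}
We condition on $z_i$. Let $\mathcal N$ be the number of chains with $k_0=l$, $j_0\neq i$, $d_{ij_0}\le r$ and $D_{ij_0}\le w$. Suppose that the phases at some positions of the chain are frozen at arbitrary values in $\supp f_0$. We claim that the expected number of ways to fill the other positions with new particles is $\lesssim M:=1+Nr^2wp_l$.

If no position is frozen, Lemma~\ref{lem:vol} and \eqref{eq:chain} give $\lesssim Nr^2w^4p_l\lesssim M$. Otherwise let $a^*$ be the last frozen position, and integrate the free positions in decreasing order.
\begin{itemize}
\item The positions after $a^*$ contribute $\lesssim1$, by \eqref{eq:chain}.
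\item For a free position $a<a^*$, the triangle inequality gives $|z_{j_a}-z_{j_{a^*}}|\le2w_{k_a-1}$. If $a\ge1$, we keep only this condition and the link with $j_{a-1}$. Lemma~\ref{lem:vol} and \eqref{eq:pk} then give a factor $\lesssim N\delta_{k_a}^2w_{k_a-1}^3\le1$.
\item If the position $0$ is free, we use in the same way its link with $i$. The factor is $\lesssim Nr^2w\,w_{l-1}^3\le M$.
\end{itemize}
This proves the claim. Now expand $\mathcal N^q$ as a sum over $q$ chains, and expose them one after the other. In each chain, the positions occupied by $i$ or by an index already seen are frozen, and there are at most $C_{q,m}$ choices for these positions and indices. Hence $\E\,\mathcal N^q\le(C_{q,m}\Theta^CM)^q$. Markov's inequality with $q\ge10/c$ and a union bound give (c).

\step{Step 4. Proof of (e).}
By \eqref{eq:comp} and \eqref{eq:S}, moving $\gamma$ in $\Gamma_k$ by $\La^{-4}\delta_k$ changes the integral by $\lesssim\delta_k/\La$. It is thus enough to take $\gamma$ in a net and $t$ in a grid of step $N^{-2}$. The logarithm of the number of cases is $\lesssim\La^4$.

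Given $z_i$, the variables $Y_j=\frac1N\int_0^tK^{(k)}(\bar X_{ij}+\gamma)\,ds$ are independent. They satisfy $|Y_j|\lesssim\La^2\kappa_{ij}$, by \eqref{eq:comp} and Lemma~\ref{lem:pass}. A dyadic decomposition and Lemma~\ref{lem:vol} give $\E\kappa_{ij}^2\lesssim N^{-2}$. By Bernstein's inequality, in all our cases the sum of the $Y_j\mathbf 1_{\kappa_{ij}<\kappa_k}$ differs from its mean by
$$
\lesssim\La^4N^{-1/2}+\La^6\kappa_k\lesssim\delta_k/\La .
$$
Removing the indicator changes the mean by $\lesssim\La^2/(N\kappa_k)\le\La^{15}u\,\delta_k$. The mean is then $\frac{N-1}N\int_0^t(K^{(k)}*\rho_f)(\bar X_i+\gamma)\,ds$. Since $\chi$ is even, $|K^{(k)}*\rho_f-E|\lesssim\ep^2+b_k^2\lesssim\delta_k/\La$. This proves (e).
\end{proof}

\subsection{The linearized particle system}

Let $J_i(t)=\nabla E_t(\bar X_i(t))$ and $U_i(t,s)=D\Phi_{t,s}(\bar Z_i(s))$. The solution of $\ddot\xi_i=J_i\xi_i+\dot h_i$ with zero initial data and $h_i(0)=0$ is given by
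\begin{equation}\label{eq:Duh}
\bigl(\xi_i,\dot\xi_i-h_i\bigr)(t)=\int_0^tU_i(t,s)\bigl(h_i(s),0\bigr)\,ds .
\end{equation}
We use this formula to define $\xi=\mathcal Gh$ for any continuous $h$. Choose $\ell\in2^{\mathbb N}\ep$ with $\frac12\La^{-1/3}<\ell\le\La^{-1/3}$, and set
$$
K^\lo=K*\chi_\ell*\chi_\ell,\qquad K^\hi=K_\ep-K^\lo .
$$
For $h=(h_i)_{i\in\mathcal I_0}$ continuous on an interval $[0,T^*]\subset[0,T]$, and $\xi=\mathcal Gh$, we define
\begin{align*}
(\mathcal B^\lo h)_i(t)&=-\frac1N\sum_{j\in\mathcal I_0}\int_0^t\nabla K^\lo(\bar X_{ij})\xi_j\,ds,\\
(\mathcal B^\hi h)_i(t)&=-\frac1N\sum_{j\in\mathcal I_0,\ D_{ij}\ge1/\La}\ \int_0^t\nabla K^\hi(\bar X_{ij})\xi_j\,ds .
\end{align*}
We use the norms $\|h\|_\infty=\sup_{t,i}|h_i(t)|$ and $\|h\|_2=\sup_t(\frac1N\sum_i|h_i(t)|^2)^{1/2}$. In both of them, $\xi$ and $\dot\xi$ are $\lesssim h$.

\begin{prop}\label{prop:lin}
With high probability, for all $T^*$ and $h$,
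$$
\|h\|_\infty\lesssim\La^{1/2}\,\|h-\mathcal B^\lo h-\mathcal B^\hi h\|_\infty .
$$
\end{prop}

\begin{proof}
We cut $[0,T]$ into intervals $I$ of equal length $\theta\in[\frac12\ell^{1/2},\ell^{1/2}]$, and set
$$
\mathsf k_I(z,z')=\mathbf 1_{|z-z'|\ge1/\La}\int_I\nabla K^\hi\bigl(X_s(z)-X_s(z')\bigr)\,ds .
$$
Let $\mathsf k_I^+$ be the same expression with $|\nabla K^\hi|$ in the integral. Lemma~\ref{lem:pass} and the bound on $\rho_f$ give
\begin{equation}\label{eq:kplus}
\mathsf k_I^+/N\lesssim u\La,\qquad\int\mathsf k_I^+(z,z')f_0(z')\,dz'\lesssim\theta .
\end{equation}
In the first two steps, we treat the nine entries of $\mathsf k_I$ separately.

\step{Step 1. Velocity averaging.}
We show that the operator $\mathcal M_I$ with kernel $\mathsf k_I$ on $L^2(f_0)$ has norm $\lesssim\theta\ell^{1/5}$.

By Schur's test and \eqref{eq:bilip}, removing the indicator costs $\lesssim\theta\La^{-3}$. Next, $K^\hi$ is the sum of the $K_b-K_{2b}$ over $b=\ep,2\ep,\dots,\ell/2$, and of $K_\ell-K^\lo$. Each term has the form $L_b=b^{-2}L(\cdot/b)$ with $b\le\ell$, where $L$ is one of two fixed smooth functions supported in the ball of radius $2$.

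For a given $b$, cut $I$ into pieces of length $\tau\approx b^{3/5}$. On each piece we use as variables the phases at its left endpoint, which we call time $0$. Replacing the orbits by straight lines moves them by at most $\Theta\tau^2\le b$. By Schur's test, this costs $\lesssim\tau^3/b\lesssim\tau b^{1/5}$.

For straight lines, the operator maps a function $a$ to $\int_0^\tau\Psi(s,x+sv)\,ds$, where
$$
\Psi(s)=\nabla L_b*\varrho(s),\qquad\varrho(s,x)=\int(af)(x-sv,v)\,dv,\qquad\|\varrho(s)\|_{L^2}\lesssim\|a\|_{L^2(f)} .
$$
We apply Plancherel's identity in $x$, then in the component of $v$ along the frequency $\zeta$. Since $|\widehat{\nabla L_b}(\zeta)|^2\le Cb|\zeta|$, we get
$$
\iint_{|v|\le\Theta}\Bigl|\int_0^\tau\Psi(s,x+sv)\,ds\Bigr|^2dx\,dv\lesssim\int_0^\tau\!\!\int\frac{|\hat\Psi(s,\zeta)|^2}{|\zeta|}\,d\zeta\,ds\lesssim b\tau\|a\|_{L^2(f)}^2 .
$$
As $\sqrt{b\tau}\approx\tau b^{1/5}$, the claim follows by summing over the pieces and over $b$.

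\step{Step 2. The high frequencies.}
Consider the matrices $M_I=(\frac1N\mathsf k_I(z_i,z_j))_{i,j}$ and $M_I^+=(\frac1N\mathsf k^+_I(z_i,z_j))_{i,j}$. By \eqref{eq:kplus} and Bernstein's inequality, outside an event of probability $N^{-10}$ all the rows of all the $M_I^+$ have sums $\lesssim\theta$. These matrices are symmetric, so $\|M_I^+\|\lesssim\theta$.

For $M_I$ we use Rudelson's inequality \cite{Rud}. If $Y_1,\dots,Y_N$ are independent bounded random vectors in a Hilbert space, then
\begin{equation}\label{eq:Rud}
\E\Bigl\|\sum Y_j\otimes Y_j\Bigr\|\le2\Bigl\|\sum\E\,Y_j\otimes Y_j\Bigr\|+C\log N\ \E\max_j|Y_j|^2 .
\end{equation}
(This form follows by symmetrization from the lemma of \cite{Rud}, applied in the span of the $Y_j$.)

The matrix $M_I$ has zero diagonal. It is therefore four times the average, over all subsets $S$ of labels, of its block with rows in $S$ and columns outside $S$. Hence $\E\|M_I\|\le4\E\|M'\|$, where $M'=(\frac1N\mathsf k_I(z_i,z'_j))_{i,j}$ and $(z_j')$ is an independent copy of the sample.

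Apply \eqref{eq:Rud} to the columns $Y_j$ of $M'$, conditionally on $(z_i)$. By \eqref{eq:kplus} and Bernstein's inequality, $\E\max|Y_j|^2\lesssim u\La$. The matrix $\sum\E\,Y_j\otimes Y_j$ is the Gram matrix of the vectors $W_i=N^{-1/2}\mathsf k_I(z_i,\cdot)$ of $L^2(f_0)$, so it has the same norm as $\sum W_i\otimes W_i$. We have $|W_i|^2\lesssim u\La$ and $\sum\E\,W_i\otimes W_i=\mathcal M_I^*\mathcal M_I$. A second application of \eqref{eq:Rud} gives
$$
\E\|M_I\|\lesssim\|\mathcal M_I\|+\sqrt{u\La}\lesssim\theta\ell^{1/5}.
$$
So $\sum_I\|M_I\|\lesssim\ell^{1/5}$ with high probability.

Restricting these matrices to $\mathcal I_0$ does not increase their norms. In the integral defining $\mathcal B^\hi h$, replace $\xi$ on each complete interval $I$ by its value at the left endpoint. The error is controlled by $M_I^+\int_I|\dot\xi|$, and the last incomplete interval is also controlled by $M_I^+$. We obtain
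\begin{equation}\label{eq:hi}
\|\mathcal B^\hi h\|_2\lesssim(\ell^{1/5}+\theta)\|h\|_2\lesssim\ell^{1/5}\|h\|_2,\qquad\|\mathcal B^\hi h\|_\infty\lesssim\|h\|_\infty .
\end{equation}

\step{Step 3. A Lagrangian formula for the response.}
Let $G(t,s,z)$ be the derivative of the position at time $t$ with respect to the velocity at time $s$, along the orbit of $z$. Define operators on $L^2(\R^3;\R^3)$ by
$$
\langle e',\mathcal T(t,s)e\rangle=\int e'(X_t(z))\cdot G(t,s,z)\,e(X_s(z))\,f_0(z)\,dz,\qquad\mathcal Pe=-K*\dive e .
$$
Up to a sign, $\mathcal P$ is the orthogonal projection on $\mathcal H$. Let $X_{t,s}$ be the position of $\Phi_{t,s}$. An integration by parts in $v$ at time $s$ gives
$$
\langle\nabla\psi,\mathcal T(t,s)e\rangle=-\iint(\psi\circ X_{t,s})\;e\cdot\nabla_vf_s\,dx\,dv .
$$
Comparing with Duhamel's formula for \eqref{eq:lin}, we see that $\mathcal Re(t)=\mathcal P\int_0^t\mathcal T(t,s)e(s)\,ds$.

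The same identity gives $|\langle\nabla\psi,\mathcal T e\rangle|\lesssim\|\psi\|_{L^2}\|e\|_{L^2}$. The flow is symplectic, so $\mathcal T(t,s)^*=-\mathcal T(s,t)$, and the bound also holds with the two arguments exchanged. Let $\mathcal T^\ell$ be $\mathcal T$ composed on both sides with the convolution by $\chi_\ell$. Since $\|\psi-\chi_\ell*\psi\|_{L^2}\le\ell\|\nabla\psi\|_{L^2}$, we deduce
\begin{equation}\label{eq:Tl}
\|\mathcal P(\mathcal T-\mathcal T^\ell)(t,s)\|_{\mathcal H\to\mathcal H}\lesssim\ell .
\end{equation}

\step{Step 4. The low frequencies.}
Define
\begin{align*}
\mathcal S\xi(t)&=\frac1N\sum_{j\in\mathcal I_0}\chi_\ell(\cdot-\bar X_j(t))\,\xi_j(t),\\
\mathcal T_N(t,s)e&=\frac1N\sum_{j\in\mathcal I_0}\chi_\ell(\cdot-\bar X_j(t))\,G(t,s,z_j)\,(\chi_\ell*e)(\bar X_j(s)).
\end{align*}
By Chernoff's inequality on a grid, $\sup_{t,x}\frac1N\sum_j\chi_\ell(x-\bar X_j(t))\lesssim1$ with high probability. By the Cauchy-Schwarz inequality, $\mathcal S$ and the sampling map $e\mapsto((\chi_\ell*e)(\bar X_j))_j$ then have norms $\lesssim1$ between $L^2$ and the normalized $\ell^2$.

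If the sum defining $\mathcal T_N$ ran over all labels, it would be an average of independent operators with mean $\mathcal T^\ell$. These operators vanish at $t=s$. Together with their derivatives in $t$, they have Hilbert-Schmidt norms $\lesssim\ell^{-4}$. The variance of the average is therefore $\lesssim\ell^{-8}/N$. By Lemma~\ref{lem:sample}(a), the missing labels form a fraction $\lesssim u^{5/2}$. So with high probability
$$
\int_0^T\sup_{t\ge s}\|(\mathcal T_N-\mathcal T^\ell)(t,s)\|\,ds\lesssim\ell^{-4}(N^{-1/2}+u^{5/2})\lesssim\ell .
$$
With \eqref{eq:Tl}, the operator $\mathcal R_Ne(t)=\mathcal P\int_0^t\mathcal T_N(t,s)e(s)\,ds$ is within $\Theta^C\ell$ of $\mathcal R$ on $C([0,T^*];\mathcal H)$. Hence iii) holds for $\mathcal R_N$, with $2\Theta$ instead of $\Theta$.

Given $h$, let $e=\mathcal P\mathcal S\mathcal Gh$ and $a=h-\mathcal B^\lo h$. We have $(\mathcal B^\lo h)_i=\int_0^t(\chi_\ell*e)(s,\bar X_i)\,ds$. Consequently $\mathcal P\mathcal S\mathcal G\mathcal B^\lo h=\mathcal R_Ne$, that is, $e-\mathcal R_Ne=\mathcal P\mathcal S\mathcal Ga$. Thus $\sup_t\|e\|_{L^2}\lesssim\|a\|_2$. Using also $\|\chi_\ell\|_{L^2}=C\ell^{-3/2}$, we get
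\begin{equation}\label{eq:lo}
\|h\|_2\lesssim\|h-\mathcal B^\lo h\|_2,\qquad\|\mathcal B^\lo h\|_\infty\lesssim\ell^{-3/2}\|h\|_2 .
\end{equation}

\step{Step 5. Conclusion.}
Let $r=h-\mathcal B^\lo h-\mathcal B^\hi h$. By \eqref{eq:hi} and \eqref{eq:lo}, $\|h\|_2\lesssim\ell^{1/5}\|h\|_2+\|r\|_\infty$, so $\|h\|_2\lesssim\|r\|_\infty$. Then $r'=r+\mathcal B^\lo h$ satisfies $\|r'\|_\infty\lesssim\La^{1/2}\|r\|_\infty$. Fix $n$, depending only on $\eta$, with $\ell^{n/5}\le N^{-1/2}$, and iterate the equation $h=r'+\mathcal B^\hi h$:
$$
\|h\|_\infty\le\sum_{k<n}\|(\mathcal B^\hi)^kr'\|_\infty+\sqrt N\,\|(\mathcal B^\hi)^nh\|_2\lesssim\|r'\|_\infty+\|h\|_2 .
$$
This is the announced bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We work on the events of Lemma~\ref{lem:sample} and Proposition~\ref{prop:lin}, and the argument is now deterministic. From now on $\xi_i=X_i-\bar X_i$, and $k(i)$ is the level of $i$. Let $[0,T^*]$ be the largest subinterval of $[0,T]$ on which
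\begin{equation}\label{eq:boot}
|\xi_i|\le\delta_{k(i)},\qquad|\dot\xi_i|\le\delta_{k(i)}\qquad\text{for all }i .
\end{equation}
Extended by a constant after $T^*$, the curve $\xi_i$ belongs to $\Gamma_{k(i)}$. We shall prove that on $[0,T^*]$
\begin{equation}\label{eq:goal}
|\xi_i|+|\dot\xi_i|\lesssim\La^{-1/2}\delta_{k(i)},
\end{equation}
which forces $T^*=T$.

Fix $i$, of level $k$. We write $\sum'$ for a sum over the $j\ne i$ which do not form a binary with $i$. Define $h_i$ by $h_i(0)=0$ and
$$
\ddot\xi_i=J_i\xi_i+\dot h_i+F_i,
$$
where $F_i=\frac1NK_\ep(X_i-X_j)$ if $\{i,j\}$ is a binary, and $F_i=0$ if $i$ is in no binary. The error made in linearizing $E$ is $\lesssim\delta_k^2\le\delta_k/\La$. We apply Lemma~\ref{lem:sample}(e) with $\gamma=\xi_i$. By \eqref{eq:NR}, its sum contains all the terms of $\sum'$, and at most one more, of size $\lesssim\La^2\kappa_k$. Therefore
\begin{equation}\label{eq:h}
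\Bigl|h_i(t)-\frac1N\sideset{}{'}\sum_j\int_0^t\Delta_j\,ds\Bigr|\lesssim\frac{\delta_k}\La,\qquad\Delta_j=K_\ep(X_i-X_j)-K^{(k)}(X_i-\bar X_j).
\end{equation}

\step{Step 1. Strongly deflected sources.}
Consider the $j$ of a given level $l\ge1$ such that $\delta_l^2\ge u\la\delta_k$. This covers all the levels $l\ge\max(k,1)$. Set $\delta=\delta_{\max(k,l)}$.

If $d_{ij}\le3\delta$, then $D_{ij}>w_k\ge\La\delta_m$ by \eqref{eq:NR}. So Lemma~\ref{lem:pass} applies to both $X_i-X_j$ and $X_i-\bar X_j$. If $d_{ij}>3\delta$, the segment joining these two points stays at distance at least $|\bar X_{ij}|/3\ge b_k$ from the origin. The two kernels agree there, so $|\Delta_j|\le C\delta_l|\bar X_{ij}|^{-3}$. Altogether,
$$
\frac1N\int|\Delta_j|\lesssim\frac1{N\la D_{ij}}\quad\text{if }d_{ij}\le3\delta,\qquad\frac1N\int|\Delta_j|\lesssim\frac{\delta_l}{Nd_{ij}^2D_{ij}}\quad\text{otherwise}.
$$
In both cases the bound is $\lesssim\kappa_k$, by \eqref{eq:NR}. We sum over dyadic classes with Lemma~\ref{lem:sample}(c). These sources contribute
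$$
\lesssim\kappa_k+\frac{\delta^2p_l}\la+\delta_lp_l\lesssim\kappa_k+u^{5/2}\la\frac{\delta^2}{\delta_l^2}\lesssim\frac{\delta_k}\La .
$$
For the last inequality, use $\delta=\delta_l$ if $l\ge k$, and $\delta_l^2\ge u\la\delta_k$ if $l<k$.

\step{Step 2. The other sources, when $k\ge1$.}
They have a level $l<k$, and $\delta_l\le\delta':=\la+\sqrt{u\la\delta_k}$. We split
$$
\Delta_j=\bigl[K^{(k)}(X_i-X_j)-K^{(k)}(X_i-\bar X_j)\bigr]+\bigl(K_\ep-K^{(k)}\bigr)(X_i-X_j).
$$
By \eqref{eq:comp} and \eqref{eq:S}, the brackets contribute $\lesssim\La^3\delta_{k-1}=\delta_k/\La$.

The last term vanishes unless $\min_{[0,T^*]}|X_i-X_j|\le b_k$. In that case $d_{ij}\le3\delta_k$, so $D_{ij}>w_k$. Consider the dyadic class
$$
\min|X_i-X_j|+\la\approx s,\qquad D_{ij}\approx w,\qquad\text{with }\ \la\le s\le2b_k,\quad w\ge w_k .
$$
By Lemma~\ref{lem:pass}, each of its members contributes $\lesssim1/(Nsw)$. Their orbits $\bar X_j$ pass within $C(s+\delta')$ of the curve $\bar X_i+\xi_i$. We count them with Lemma~\ref{lem:sample}(d), at the radius $r=C(s+\delta')+(\delta_k/(Nw^4))^{1/3}$. Their number is
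$$
\lesssim1+N(s+\delta')^2w^4+(N\delta_k^2w^4)^{1/3}.
$$
Summing over the classes, we find a contribution
$$
\lesssim\frac1{N\la w_k}+b_k+\frac{\delta'^2}\la+\frac{(N\delta_k^2)^{1/3}}{N\la}\lesssim\kappa_k+\frac{\delta_k}\La+\la+u^{2/3}\delta_k\lesssim\frac{\delta_k}\La .
$$
Thus $|h_i|\lesssim\delta_k/\La$ for every particle of level $k\ge1$. If it is not in a binary, \eqref{eq:goal} follows from \eqref{eq:Duh}.

\step{Step 3. Binaries.}
Let $\{i,j\}$ be a binary, so that $F_j=-F_i$. Since $D_{ij}\le w_m$, we have $|J_i-J_j|\lesssim w_m$ and $|\ddot{\bar X}_{ij}-J_i\bar X_{ij}|\lesssim w_m^2$. Moreover $w_m^2\le\delta_m/\La$ by \eqref{eq:top}. So $\xi_i+\xi_j$ and $y=X_i-X_j$ solve
$$
\ddot\xi_i+\ddot\xi_j=J_i(\xi_i+\xi_j)+\dot h,\qquad\ddot y=J_iy+2F_i+\dot{\tilde h},\qquad|h|+|\tilde h|\lesssim\delta_m/\La ,
$$
with $h(0)=\tilde h(0)=0$. By \eqref{eq:Duh}, $\xi_i+\xi_j$ and its derivative are $\lesssim\delta_m/\La$.

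For the relative motion, set $Y(t)=U_i(0,t)(y,\dot y)(t)$ and $R=\La^{-1/2}\delta_m$. For $s\le t$,
$$
|Y(t)-Y(s)|\lesssim\La^{-1/2}R+\int_s^t|F_i| .
$$
Assume that $|Y(s)|\ge R$. As long as $|Y(t)-Y(s)|\le\La^{-1/4}R$, Lemma~\ref{lem:pass} applies with $(y_0,\dot y_0)(t)=U_i(t,0)Y(s)$ and $\omega=|Y(s)|$. With \eqref{eq:top}, it gives
$$
\int_s^t|F_i|\lesssim\frac1{N\la R}\le\frac R\La .
$$
By continuity, $|Y(t)-Y(s)|\le\La^{-1/4}R$ on the whole of $[s,T^*]$. Applying this at the first time when $|Y|\ge R$, if there is one, we get $|Y(t)-Y(0)|\le3R$ on $[0,T^*]$. Finally, $\bar Z_i-\bar Z_j$ differs from $U_i(t,0)Y(0)$ by $\lesssim w_m^2$. So $\xi_i-\xi_j$ and its derivative are $\lesssim R$, and \eqref{eq:goal} holds for binaries.

\step{Step 4. Particles of level zero.}
If $k=0$, Step 1 deals with all the sources outside $\mathcal I_0$. For $j\in\mathcal I_0$, Taylor's formula gives
$$
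|\Delta_j+\nabla K_\ep(\bar X_{ij})\xi_j|\le\frac{C\delta_0^2}{\la\,(|\bar X_{ij}|+\la)^3}.
$$
By \eqref{eq:S}, these errors contribute $\lesssim\delta_0^2/\la=\delta_0/\La$.

We now split $K_\ep=K^\lo+K^\hi$. Adding the term $j=i$ to the low frequency sum costs $\lesssim\delta_0\ell^{-3}/N$. By \eqref{eq:S}, dropping the pairs with $D_{ij}<1/\La$ from the high frequency sum costs $\lesssim\delta_0(\La^{-3}+\kappa_0/\la)$. So for $h=(h_i)_{i\in\mathcal I_0}$, which satisfies $\xi=\mathcal Gh$, the bound \eqref{eq:h} becomes
$$
\|h-\mathcal B^\lo h-\mathcal B^\hi h\|_\infty\lesssim\delta_0/\La .
$$
Proposition~\ref{prop:lin} gives $\|h\|_\infty\lesssim\La^{-1/2}\delta_0$, and \eqref{eq:goal} follows.

\step{Step 5. Conclusion.}
We have shown that \eqref{eq:boot} holds on $[0,T]$. The first bound in \eqref{eq:main} follows from $2\delta_m\le N^{-1/4}$. By Lemma~\ref{lem:sample}(a), the mean square error is
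$$
\lesssim\delta_0^2+\sum_{l=1}^mp_l\delta_l^2\lesssim\la^2/\La^2,
$$
which gives the second one. For a law supported in a ball of radius $\Theta$ of $\R^6$, one has $\E\,W_1(\mu_N(0),f_0)\le C\Theta N^{-1/6}$ \cite{FG}. By Markov's inequality and \eqref{eq:bilip}, with high probability the empirical measure of the $\bar Z_i(t)$ is at distance $\lesssim N^{-1/6}$ from $f_t$ for all $t\le T$. The third bound follows. The total probability of the excluded events is at most $C\Theta^{-2}\le N^{-c}$. \qed

\subsection{Proof of Proposition~\ref{prop:rough}}

For $f_0\in C_c^\infty$, the solution is global, smooth and compactly supported at each time \cite{Pfa}, which gives i) and ii). For a steady state, i) is assumed, and $|D\Phi_{t,s}|\le e^{C|t-s|}$. In both cases, Duhamel's formula for \eqref{eq:lin} gives
$$
\|\mathcal Re(t)\|_{L^2}\le C\|g(t)\|_{L^2}\le C\int_0^t\|e(s)\|_{L^2}\,ds,
$$
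where $C$ depends only on the supports and on $\sup_t\|\nabla_vf_t\|_\infty$. Gr\"onwall's lemma yields iii) with the constant $e^{CT}$. \qed

\subsection{Proof of Proposition~\ref{prop:gal}}

\step{Step 1. Regularity.}
The support $\{H\le H_0\}$ is compact. We have
$$
\rho_Q=4\pi\sqrt2\int_0^\infty F(\phi+s)\sqrt s\,ds,
$$
which is a locally $C^{1,1}$ function of $\phi$. By elliptic regularity $\phi\in C^{3,\alpha}$, so $E=-\nabla\phi\in W^{2,\infty}$ and $Q$ is Lipschitz. This gives i).

\step{Step 2. Polynomial shear.}
We write $\Phi_t$ for the autonomous flow, and $r=|x|$. Along an orbit, $\sigma=r^2/2$ solves
$$
\ddot\sigma=2H-\bigl(2\phi(r)+r\phi'(r)\bigr).
$$
The derivative of the bracket with respect to $\sigma$ is $\rho_Q+\phi'/r$, which lies between two positive constants on the support. By Sturm's comparison theorem applied to $\dot\sigma$, every nonconstant $\sigma$ is periodic, with a period $\tau$ between two positive constants.

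Take $z=(x,v)$ with $H<H_0$, $x\wedge v\ne0$ and $\sigma$ not constant. Such points are dense in the support. Then $\Phi_{\tau(z)}z=O(z)z$, where $O(z)$ is a rotation around $x\wedge v$ acting on both $x$ and $v$. The zeros of $\dot\sigma$ are simple, so $\tau$ and $O$ are $C^1$ near $z$. The flow commutes with rotations, whence
$$
\Phi_{n\tau(z)}z=O(z)^nz,\qquad (D\Phi_{n\tau})(z)=O^nM^n,\qquad M=O^{-1}(D\Phi_\tau)(z).
$$
Differentiating the first identity in $z$ shows that $|M^n|\le C(z)\,n$. So $M$ has spectral radius at most one.

On the other hand, $|M|$ is bounded uniformly in $z$, because $\tau$ is. Writing the $6\times6$ matrix $M$ in triangular form in an orthonormal basis, we get $|M^n|\le Cn^5$ with a uniform constant. By density and reversibility, $|D\Phi_t|\le C(1+|t|)^5$ on the whole support. This gives ii).

\step{Step 3. Polynomial response.}
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(|F'(H)|\,dx\,dv)$, on which the flow acts unitarily. Let $\Pi$ be the orthogonal projection on the functions of $H$. We use Antonov's inequality \cite{Ant}, in the form proved by Lemou, M\'ehats and Rapha\"el \cite[Section 2]{LMR}:
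\begin{equation}\label{eq:Ant}
\|\psi-\Pi\psi\|^2\le\int|\nabla\psi|^2\,dx\qquad\text{for all }\psi\in\dot H^1(\R^3).
\end{equation}

The solution of \eqref{eq:lin} is $g=|F'(H)|\,q$, with $q(t)=\int_0^t(v\cdot e(s))\circ\Phi_{s-t}\,ds$. Let $q_+$ and $q_-$ be the even and odd parts of $q$ in $v$. Since $v\cdot e$ is odd, $\Pi q=\Pi q_+=0$. Write $e_1=\mathcal Re=-\nabla\psi$, with $\Delta\psi=\rho_g$. By \eqref{eq:Ant},
$$
\|e_1\|_{L^2}^2=-\int\psi\rho_g\,dx=-\langle q_+,\psi-\Pi\psi\rangle\le\|q_+\|\,\|e_1\|_{L^2}.
$$
Hence $\mathcal E:=\|q\|^2-\|e_1\|_{L^2}^2\ge\|q_-\|^2$.

The current $j=\int vg\,dv$ satisfies $\|j\|_{L^2}\le C\|q_-\|\le C\sqrt{\mathcal E}$. By the continuity equation, $\partial_te_1$ is the orthogonal projection of $j$ on $\mathcal H$. Since $\frac d{dt}\|q\|^2=2\int j\cdot e\,dx$, we obtain
$$
\frac{d\mathcal E}{dt}=2\int j\cdot(e-e_1)\,dx\le C\sqrt{\mathcal E}\,\|e-e_1\|_{L^2},\qquad\|\partial_te_1\|_{L^2}\le C\sqrt{\mathcal E}.
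$$
Both $\mathcal E$ and $e_1$ vanish at time $0$. Integrating twice gives
$$
\|e_1(t)\|_{L^2}\le Ct^2\sup_{s\le t}\|(e-\mathcal Re)(s)\|_{L^2}.
$$
So iii) holds with the constant $1+CT^2$. \qed

\begin{thebibliography}{99}

\bibitem{Ant} V. A. Antonov, \emph{Remarks on the problem of stability in stellar dynamics}, Soviet Astron. 4 (1961).

\bibitem{BH} W. Braun and K. Hepp, \emph{The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles}, Comm. Math. Phys. 56 (1977).

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

\bibitem{CR} E. Caglioti and F. Rousset, \emph{Long time estimates in the mean field limit}, Comm. Math. Phys. 277 (2008).

\bibitem{Dob} R. L. Dobrushin, \emph{Vlasov equations}, Funct. Anal. Appl. 13 (1979).

\bibitem{Due} M. Duerinckx, \emph{On the size of chaos via Glauber calculus in the classical mean-field dynamics}, Comm. Math. Phys. 382 (2021).

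\bibitem{DJ} M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions: the 2D Vlasov-Poisson equation and fluctuations}, arXiv:2608.04104.

\bibitem{FHP} M. Feistl-Held and P. Pickl, \emph{On the mean-field limit for the Vlasov-Poisson system}, preprint (2025).

\bibitem{FG} N. Fournier and A. Guillin, \emph{On the rate of convergence in Wasserstein distance of the empirical measure}, Probab. Theory Related Fields 162 (2015).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

\bibitem{GHH} J. Goodman, D. C. Heggie and P. Hut, \emph{On the exponential instability of $N$-body systems}, Astrophys. J. 415 (1993).

\bibitem{Grass} P. Gra\ss, \emph{Microscopic derivation of Vlasov equations with singular potentials}, PhD thesis, LMU M\"unchen (2019).

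\bibitem{HKN} D. Han-Kwan and T. T. Nguyen, \emph{Instabilities in the mean field limit}, J. Stat. Phys. 162 (2016).

\bibitem{Hau} M. Hauray, \emph{Mean field limit for the one dimensional Vlasov-Poisson equation}, S\'eminaire Laurent Schwartz, EDP et applications (2012--2013).

\bibitem{HJ} M. Hauray and P.-E. Jabin, \emph{Particle approximation of Vlasov equations with singular forces: propagation of chaos}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{HL1} Z. He and Z. Lin, \emph{The mean-field limit for the three-dimensional Coulomb system with independent initial data}, arXiv:2612.42283.

\bibitem{HL2} Z. He and Z. Lin, \emph{The Newtonian mean-field limit with independent initial data}, arXiv:2612.43694.

\bibitem{KV} J. H. Kim and V. H. Vu, \emph{Concentration of multivariate polynomials and its applications}, Combinatorica 20 (2000).

\bibitem{LP} D. Lazarovici and P. Pickl, \emph{A mean field limit for the Vlasov-Poisson system}, Arch. Ration. Mech. Anal. 225 (2017).

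\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Orbital stability of spherical galactic models}, Invent. Math. 187 (2012).

\bibitem{Pfa} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).

\bibitem{Rud} M. Rudelson, \emph{Random vectors in the isotropic position}, J. Funct. Anal. 164 (1999).

\end{thebibliography}

\end{document}
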